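\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spca}{\mathsf{SPCA}}
\newcommand{\ms}{m_\star}

\title{Noisy Linear Equations from Sparse PCA:\\ Tight Hardness without Planted Clique}
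\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Efficient algorithms detect a $k$-sparse spike of strength $\theta$ from $n$ samples in $\R^d$ once $n\theta^2$ is roughly $\min\{d,k^2\}$. Reductions showing that this is optimal have so far started from planted clique or its relatives. We derive the threshold from a problem in coding theory and cryptography: learning from sparse noisy linear equations over a finite field (sparse LPN). Suppose that a polynomial-time black box beats the sparse PCA threshold by a polynomial factor, at any one polynomial scaling of $n$, $d$ and $k$. We turn it into an algorithm for sparse LPN whose sample size grows as $\eps^{-2+\kappa}$ instead of $\eps^{-2}$, where $\kappa>0$ is a constant and $\eps$ is the fraction of uncorrupted equations. This holds for every small enough constant $\eps$, and also for polynomially small $\eps$, where we show that such an algorithm would violate the low-degree prediction. One hypothesis on sparse LPN therefore gives the entire conjectured hard phase of sparse PCA, in the exact spiked covariance model and up to a factor $d^{o(1)}$. It gives the same for sparse tensor PCA of every order.
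\end{abstract}

\section{Introduction}

In the spiked covariance model we see $n$ samples from $\NN(0,I_d+\theta uu^\top)$, where $u$ is a unit vector with at most $k$ nonzero entries. Sparse principal component analysis (SPCA) asks us to detect or estimate $u$. For $\theta\le 1$, exhaustive search detects the spike when $n\theta^2\gtrsim k\log d$ \cite{BR13a}. Efficient methods need more. Diagonal thresholding \cite{JL09} works when $n\theta^2\gtrsim k^2\log d$, and ordinary PCA works when $n\theta^2\gtrsim d$ \cite{BBP05}.

Bresler, Park and Persu \cite{BPP18} reached the rate $k^2\log d$ by a black-box reduction to sparse linear regression. Their aim was to explain why two different high-dimensional problems have such similar computational behaviour. The larger question behind their work is whether the computational barriers of different inference problems have a common cause.

The known barriers fall into two families. One is built on planted clique and includes SPCA \cite{BR13b,BB19}. The other is built on noisy linear equations. It includes the hypotheses of Feige \cite{Fei02} and Alekhnovich \cite{Ale03} and supports a good deal of cryptography. The two are treated as separate assumptions; the encryption scheme of \cite{GHJS25}, for instance, needs one from each. We know of no earlier reduction from noisy linear equations to SPCA. The objects look quite different. A hard system of sparse equations has about the square root of the number of possible equations, and its secret is dense. An SPCA instance is a full Gaussian matrix, and its secret is sparse.

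\subsection{Our contributions}

We give such a reduction, and it loses nothing in the exponents. Its source is sparse LPN with $N$ unknowns over $\F_q$ and $t$ unknowns per equation, where each equation is uncorrupted with probability $\eps$. The conjectured computational threshold is $\ms/\eps^2$ equations, where $\ms=N(Nq)^{t/2-1}$.

\begin{itemize}
\item For hypothesis testing: a polynomial-time test for SPCA at $n\theta^2\le d^{-\eta}\min\{d,k^2\}$, for any $\eta>0$, solves sparse LPN with $q=N^{1-o(1)}$ and large constant $t$ from $\ms/\eps^{2-\kappa}$ equations (Theorem~\ref{thm:main}). All polynomial relations among $n,d,k$ are covered, with weak or strong spikes. Under the resulting hardness hypothesis the exponent of $k$ in \cite{BPP18} is optimal for $k\le\sqrt d$, and PCA is optimal in the exponent for larger $k$.
\item For estimation and support recovery: the same threshold applies (Corollary~\ref{cor:hard}).
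\item For tensors: the same hypothesis gives the conjectured threshold of sparse tensor PCA at every order (Theorem~\ref{thm:tensor}).
\item The noise may be constant. A polynomial improvement for SPCA already yields an improvement for sparse LPN at constant $\eps$, in time $m^{1+O(1/t)}$ on $m$ equations. So the hypothesis is needed only along a single sequence $\eps\to0$, which may decay arbitrarily slowly.
\end{itemize}

The hypothesis concerns the dependence on $\eps$ just above $\ms$ equations. It is not the version most common in cryptography, which has polynomially fewer than $\ms$ equations, and we do not know a reduction from that version. We also need a field of polynomial size.

\section{Preliminaries}

\subsection{Problem formulation for SPCA}

The data are a matrix $X\in\R^{n\times d}$ with independent rows. The hypotheses are
\[
H_0:\ \text{rows}\sim\NN(0,I_d),\qquad H_1:\ \text{rows}\sim\NN(0,I_d+\theta uu^\top).
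\]
Call a unit vector \emph{flat $k$-sparse} if it has between $2$ and $k$ nonzero entries, all of the same magnitude. Such vectors satisfy the conditions that \cite{BPP18} place on the spike. Restricting to them only strengthens a lower bound.

We regard $n,k,\theta$ as efficiently computable functions of $d$. As is usual for reductions between Gaussian problems, we allow real arithmetic and Gaussian sampling.

\begin{condition}[Black-box condition]\label{cond:box}
For all large $d$, the test $\spca(X)\in\{0,1\}$ errs with probability at most $\delta$ under $H_0$, and with probability at most $\delta$ under $H_1$ for each flat $k$-sparse $u$.
\end{condition}

\subsection{Background on sparse LPN}

Throughout, $q$ is a power of two, $\F=\F_q$, and $\Tr\colon\F\to\F_2$ is the trace.

\begin{definition}[Sparse LPN]
An instance consists of $m$ independent equations $(a,y)$. The vector $a\in\F^N$ is uniform among those with exactly $t$ nonzero entries. In the \emph{null} case $y$ is uniform in $\F$. In the \emph{planted} case there is a uniformly random secret $x\in\F^N$, shared by all equations. Each $y$ equals $\langle a,x\rangle$ with probability $\eps$ and is uniform otherwise. The task is to tell the two cases apart.
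\end{definition}

For $q\le N$, put
\[
\ms=N(Nq)^{t/2-1}.
\]
Up to logarithmic factors, this is where polynomial-time spectral algorithms begin to work at constant $\eps$, and there are matching sum-of-squares lower bounds \cite{KM25}. The expected dependence on the noise is $\eps^{-2}$; see \cite{BH26,Mao26} for $q=2$ and Section~\ref{sec:evidence} for general $q$. We assume only that the exponent $2$ cannot be lowered.

\begin{hypothesis}[$\mathsf{LPN}(\gamma)$, for $0<\gamma\le1$]\label{hyp}
For infinitely many even $t$, and for every $\kappa\in(0,1)$, there is a sequence of parameters with
\[
N\to\infty,\quad q=N^{\gamma+o(1)}\le N,\quad N^{-1/2}\le\eps=o(1),\quad m=\lceil\eps^{-2+\kappa}\ms\rceil
\]
on which no randomized polynomial-time test for sparse LPN has both error probabilities at most $1/3$.
\end{hypothesis}

\section{Algorithms and main results}

We begin with the reason a secret over a large field is a sparse spike. We then explain how to manufacture a full table of equations, and state the reduction and its guarantees. Proofs are in the appendices.

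\subsection{The linear model}\label{sec:model}

Fix an integer $r\ge1$ and let $t=2h$ with $h\ge 2r+5$. Set aside $3h+r$ disjoint groups of $M=\lfloor N/(2t)\rfloor$ unknowns each. Divide the groups into five families:
\[
|\mathcal U|=|\mathcal V|=h,\qquad|\mathcal C|=h-r,\qquad|\mathcal L|=|\mathcal L'|=r .
\]
For a family $\mathcal G$, a \emph{$\mathcal G$-form} is a vector in $\F^N$ with exactly one nonzero entry in each group of $\mathcal G$, and none elsewhere. The \emph{class} of a form is the set of its nonzero multiples. Let
\[
A=M(q-1),\qquad B=Mq/2,\qquad P=\frac{A^{h}}{q-1},\qquad P_0=\frac{A^{h-r}}{q-1}.
\]
Then $B\le A\le2B$. There are $P\le\ms$ classes of $\mathcal U$-forms, $P$ classes of $\mathcal V$-forms and $P_0$ classes of $\mathcal C$-forms.

Let $H=\{c\in\F:\Tr c=1\}$, and let $I$ be the set of $(\mathcal L\cup\mathcal L')$-forms whose nonzero entries all lie in $H$. We identify $I$ with $([M]\times H)^{2r}$, so $|I|=B^{2r}$. Suppose that for every $a\in I$ we could observe
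\begin{equation}\label{eq:table}
Y_a=\mu\,(-1)^{\Tr\langle a,x\rangle}+W_a,\qquad W_a\ \text{i.i.d.}\ \NN(0,1).
\end{equation}
The mean of $Y$ is a rank-one tensor of order $2r$. Each factor is made of $M$ blocks $((-1)^{\Tr(cx_i)})_{c\in H}$. A Hadamard transform sends every block to a multiple of a basis vector (Lemma~\ref{lem:had}). In the new basis each factor has $M$ nonzero entries out of $B$. When $q\approx N$ this is $M\approx\sqrt B$, the sparsity at which the two thresholds $k^2$ and $d$ meet. Flattening $Y$ to a matrix then gives an SPCA instance, whose computational threshold is $\mu^2\approx B^{-r}$.

\subsection{Designing the derived equations}\label{sec:cycles}

To fill the table we add up equations along cycles, so that all but $2r$ unknowns cancel. We use four pools, each holding $RP$ equations for an integer $R\ge2$. The coefficient vector of an equation is the sum of a \emph{tail}, a \emph{head} and, in two of the pools, a \emph{leg}. These are forms on the following families.
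\[
\begin{array}{c|ccc}
\text{pool}&\text{tail}&\text{head}&\text{leg}\\\hline
1&\mathcal C&\mathcal U&\mathcal L\\
2&\mathcal U&\mathcal V&\\
3&\mathcal V&\mathcal U&\\
4&\mathcal U&\mathcal C&\mathcal L'
\end{array}
\]
Every row involves exactly $t$ groups.

\begin{definition}[Cycle]\label{def:cycle}
Let $L$ be even. A \emph{cycle} is a sequence $E_1,\dots,E_L$ of equations from pools $1,2,3,2,3,\dots,2,3,4$ with two properties. The heads lie in distinct classes. There are $\lambda_1=1$ and $\lambda_2,\dots,\lambda_L\in\F\setminus\{0\}$ such that
\[
\lambda_j\head(E_j)+\lambda_{j+1}\tail(E_{j+1})=0\qquad\text{for all }j\text{ modulo }L .
\]
The $\lambda_j$ are unique, and the \emph{derived equation} of the cycle is $\sum_j\lambda_jE_j$. A cycle is \emph{isolated} if it shares no equation with another cycle.
\end{definition}

Only the two legs survive in a derived equation. There are roughly $R^LB^r$ cycles, so we fill the table once $R^L\approx B^r$. A derived equation is uncorrupted with probability $\eps^L$, which gives
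\[
\mu^2\approx\eps^{2L}\approx(R\eps^2)^LB^{-r}.
\]
The threshold $R\eps^2\approx1$ of sparse LPN is thus sent to the threshold of SPCA. If $R$ is constant then $L\asymp\log N$, and a constant-factor deficit in $R\eps^2$ becomes a polynomial deficit in $\mu^2$. This is why the noise can be constant.

The derived equations must also be independent. We take $t$ much larger than $r$, so the table is much smaller than the input and almost every cycle is isolated. We also select cycles without looking at legs or right-hand sides. Together these choices make the derived equations exactly independent.

\subsection{Algorithms}

Algorithm~\ref{alg:table} builds the table \eqref{eq:table}. It uses the parameters
\begin{equation}\label{eq:params}
\kappa=\frac1{r+4},\qquad R=\lceil\eps^{-2+2\kappa}\rceil,\qquad L=\text{least even integer with }R^L\ge A^{r+1},\qquad\beta=\eps^L,
\end{equation}
and the truncation $\psi(z)=z\mathbf 1\{|z|\le\log B\}$. Algorithm~\ref{alg:test} converts the table into one call to the black box. The integers $r_1,r_2$ and the dimension $d$ are chosen in Appendix~\ref{app:main}. If a step cannot be completed, the test answers $0$.

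\begin{algorithm}[ht]
\caption{Gaussian table from sparse equations}\label{alg:table}
\begin{algorithmic}[1]
\STATE Input: $m$ equations, integer $r$, signal level $\mu$
\STATE Split the equations into four batches of size $\lfloor m/4\rfloor$. Let pool $i$ be the first $RP$ equations of batch $i$ that have the support pattern of row $i$ in Section~\ref{sec:cycles}.
\STATE List the isolated cycles in lexicographic order of their indices, and form their derived equations.
\FOR{$a\in I$}
\STATE Take the first derived equation $(a,y)$ with coefficient vector $a$, and set $s_a=(-1)^{\Tr y}$.
\STATE Draw $g\sim\NN(0,1)$. Set $Y_a=g$ with probability $\frac12\bigl(1+s_a\frac\mu\beta\psi(g)\bigr)$, and $Y_a=-g$ otherwise.
\ENDFOR
\STATE Return $Y$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Sparse LPN from an SPCA black box}\label{alg:test}
\begin{algorithmic}[1]
\STATE Input: $m$ equations, SPCA parameters $n,d,\theta$, integers $r_1+r_2=2r$
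\STATE Run Algorithm~\ref{alg:table} with $\mu^2=2n\theta/B^{2r}$.
\STATE Apply the block Hadamard transform of Lemma~\ref{lem:had} to the last $r_2$ modes of $Y$.
\STATE Flatten to a $B^{r_1}\times B^{r_2}$ matrix. Pad it with i.i.d.\ $\NN(0,1)$ entries to an $n\times d$ matrix $Y'$.
\STATE Draw a Haar orthogonal $O\in\R^{n\times n}$, a standard Gaussian $W'\in\R^{n\times d}$, and $\zeta\sim\chi^2_n$.
\STATE Set $\tau=\min\{1,\zeta/(2n)\}$ and $X=\sqrt\tau\,OY'+\sqrt{1-\tau}\,W'$.
\STATE Return $\spca(X)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Hypothesis testing]\label{thm:main}
Fix $\gamma,\sigma\in(0,1]$ and $\alpha,\eta>0$. Suppose that $\spca$ satisfies Condition~\ref{cond:box} for parameters
\[
n=d^{\alpha+o(1)},\qquad k=d^{\sigma+o(1)},\qquad n\theta^2\le d^{-\eta}\min\{d,k^{1+\gamma}\}.
\]
There are constants $\kappa,\omega,t_0>0$, depending only on $\gamma,\sigma,\alpha,\eta$, such that for each even $t\ge t_0$ there is $\eps_0>0$ with the following property. If
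\[
q=N^{\gamma+o(1)},\qquad N^{-1/2}\le\eps\le\eps_0,\qquad m\ge\eps^{-2+\kappa}\ms ,
\]
then Algorithm~\ref{alg:test} solves sparse LPN with both error probabilities at most $\delta+o(1)$. It makes one call to $\spca$, in dimension $d\le(Nq)^\omega$, and otherwise takes time $m^{1+O(1/t)}$.
\end{theorem}

\begin{corollary}[Hardness of SPCA]\label{cor:hard}
Assume $\mathsf{LPN}(1)$. Let $n=d^{\alpha+o(1)}$ and $k=d^{\sigma+o(1)}$ with $\alpha>0$ and $0<\sigma\le1$. Suppose that $n\theta^2\le d^{-\eta}\min\{d,k^2\}$ for a constant $\eta>0$. Then no polynomial-time algorithm achieves any of the following for all flat $k$-sparse $u$:
\begin{enumerate}
\item testing $H_0$ against $H_1$ with both errors at most $1/4$;
\item finding a unit vector $\hat u$ with $\langle\hat u,u\rangle^2\ge c$ with probability $4/5$, where $c>0$ is a constant and $n\theta^2\to\infty$;
\item finding the support of $u$ with probability $4/5$, where $n\theta^2/k\to\infty$.
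\end{enumerate}
\end{corollary}

The same table serves for tensors. In \emph{sparse tensor PCA of order $p$} we must distinguish a standard Gaussian tensor $W\in(\R^d)^{\otimes p}$ from $\rho\,u_1\otimes\cdots\otimes u_p+W$, where the $u_i$ are flat $k$-sparse. Efficient algorithms are known once $\rho^2$ is roughly $\min\{d,k^2\}^{p/2}$; see \cite{CdO21}.

\begin{theorem}[Tensors]\label{thm:tensor}
Assume $\mathsf{LPN}(\gamma)$, and fix $p\ge2$, $\sigma\in(0,1]$ and $\eta>0$. Let $k=d^{\sigma+o(1)}$ and $\rho^2\le d^{-\eta}\min\{d,k^{1+\gamma}\}^{p/2}$. Then no polynomial-time test for sparse tensor PCA of order $p$ has both errors at most $1/4$.
\end{theorem}

\subsection{Comments}

\textbf{Size of the field.} The field size determines the sparsity of the spike. Any $\gamma>0$ gives a polynomial statistical--computational gap, from $k$ to $k^{1+\gamma}$. It also gives optimality of the PCA threshold for $k\ge d^{1/(1+\gamma)}$. The full $k^2$ barrier needs $\gamma=1$.

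\textbf{Random spikes.} The spike we produce has exactly $M^{r_2}$ nonzero entries. After a random signed permutation of the columns of $X$, it is uniform among flat vectors with that support size. The black box therefore only has to succeed on average over this prior.

\textbf{Running time.} The exponent $\omega$ does not depend on $t$. For a polynomial-time black box the whole reduction thus runs in time $m^{1+O(1/t)}$. If Hypothesis~\ref{hyp} holds against time $\exp(N^{c})$, for some $c>0$ that may depend on $t$ and $\kappa$, then the lower bounds above hold against time $\exp(d^{c'})$ for some $c'>0$.

\section{Evidence for the hypothesis}\label{sec:evidence}

Let $\Lambda$ be the likelihood ratio of planted to null sparse LPN. Let $\Lambda^{\le D}$ be its orthogonal projection, under the null, onto sums of functions that each depend on at most $D$ equations. The low-degree heuristic predicts hardness when $\|\Lambda^{\le D}\|=1+o(1)$ for $D$ much larger than $\log N$.

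\begin{proposition}\label{prop:ld}
Fix $t\ge2$ and let $q\le N$. If $D^t\,m\eps^2/\ms\to0$, then $\|\Lambda^{\le D}\|^2=1+o(1)$.
\end{proposition}

In Hypothesis~\ref{hyp} we have $m\eps^2/\ms\sim\eps^\kappa$. Taking $\eps=N^{-c}$, for any $0<c\le1/2$, makes the proposition apply up to degree $D=N^{\Omega(1)}$. One such choice of $\eps$ is all that the hypothesis requires.

\section{Previous work}

\textbf{Hardness of SPCA.} Berthet and Rigollet \cite{BR13b} derived the $k^2$ barrier from planted clique for a composite class of distributions. Later reductions treated estimation \cite{WBS16} and the Gaussian spiked model \cite{GMZ17,BBH18}. Brennan and Bresler \cite{BB19} obtained tight bounds at all sparsities, in certain ranges of the other parameters. They later reached further problems, including tensor PCA, from bipartite and hypergraph variants of planted clique \cite{BB20}. Bresler and Harbuzova \cite{BH25} related the spiked covariance and spiked Wigner models. Low-degree evidence for the threshold appears in \cite{DKWB24}. We borrow two devices from this line of work. The conversion of signs to Gaussians is a simple form of the rejection kernels of \cite{BBH18}. The last rotation and rescaling follow \cite{BB19}.

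\textbf{Noisy linear equations.} Sparse LPN over large fields is used in cryptography, for example in \cite{ADINZ17,DIJL23}. The reductions of \cite{BBTV25} go from dense noisy equations to sparse ones. Summing equations so that unknowns cancel is an old idea, found in \cite{BKW03} and in the even covers of \cite{FKO06}.

The closest work is that of Bresler and Harbuzova \cite{BH26}. They study noisy $k$-XOR across densities and noise levels, and combine equations to reduce it to tensor PCA with a dense spike. The idea of using cancellation to densify an instance while staying at the computational threshold is theirs. We add the passage to a sparse spike, which takes the reduction to a matrix problem with a statistical--computational gap. We also use isolated cycles of up to logarithmic length, which give exact independence at constant noise. Constraint satisfaction over large fields was used earlier to produce integrality gaps for densest subgraph \cite{BCGVZ12}, though those instances do not follow a standard planted distribution.

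\textbf{Regression and SPCA.} The reduction of \cite{BPP18} was later adapted to negative spikes, giving evidence of a $k^2$ barrier for sparse regression \cite{BDT24,KKMR24}. Sparse regression has also been related to lattice problems \cite{GVV24}.

\section{Conclusion}

A black box for SPCA that beats the known threshold also beats the known noise dependence of sparse LPN. A single hypothesis about noisy linear equations thus accounts for the whole conjectured hard phase of SPCA.

Three stronger statements remain open. We cannot start from fewer than $\ms$ equations, because cycles are then too scarce to fill the table. We cannot start from $q=2$, because the spike is then dense. Finally, our output has a weak signal in each entry, so it does not yield the planted clique conjecture itself.

{\small
\begin{thebibliography}{99}
\bibitem{Ale03} M. Alekhnovich. More on average case vs approximation complexity. FOCS, 2003.
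\bibitem{ADINZ17} B. Applebaum, I. Damg{\aa}rd, Y. Ishai, M. Nielsen, L. Zichron. Secure arithmetic computation with constant computational overhead. CRYPTO, 2017.
\bibitem{BBP05} J. Baik, G. Ben Arous, S. P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. Ann. Probab., 2005.
\bibitem{BBTV25} K. Bangachev, G. Bresler, S. Tiegel, V. Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear equations. STOC, 2025.
\bibitem{BR13a} Q. Berthet, P. Rigollet. Optimal detection of sparse principal components in high dimension. Ann. Statist., 2013.
\bibitem{BR13b} Q. Berthet, P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT, 2013.
\bibitem{BCGVZ12} A. Bhaskara, M. Charikar, V. Guruswami, A. Vijayaraghavan, Y. Zhou. Polynomial integrality gaps for strong SDP relaxations of densest $k$-subgraph. SODA, 2012.
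\bibitem{BKW03} A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. J. ACM, 2003.
\bibitem{BB19} M. Brennan, G. Bresler. Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness. COLT, 2019.
\bibitem{BB20} M. Brennan, G. Bresler. Reducibility and statistical-computational gaps from secret leakage. COLT, 2020.
\bibitem{BBH18} M. Brennan, G. Bresler, W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT, 2018.
\bibitem{BH25} G. Bresler, A. Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram--Schmidt perturbation. COLT, 2025.
\bibitem{BH26} G. Bresler, A. Harbuzova. Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016, 2026.
\bibitem{BPP18} G. Bresler, S. M. Park, M. Persu. Sparse PCA from sparse linear regression. NeurIPS, 2018.
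\bibitem{BDT24} R.-D. Buhai, J. Ding, S. Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103, 2024.
\bibitem{CdO21} D. Choo, T. d'Orsi. The complexity of sparse tensor PCA. NeurIPS, 2021.
\bibitem{DIJL23} Q. Dao, Y. Ishai, A. Jain, H. Lin. Multi-party homomorphic secret sharing and sublinear MPC from sparse LPN. CRYPTO, 2023.
\bibitem{DKWB24} Y. Ding, D. Kunisky, A. Wein, A. Bandeira. Subexponential-time algorithms for sparse PCA. Found. Comput. Math., 2024.
\bibitem{Fei02} U. Feige. Relations between average case complexity and approximation complexity. STOC, 2002.
\bibitem{FKO06} U. Feige, J. H. Kim, E. Ofek. Witnesses for non-satisfiability of dense random 3CNF formulas. FOCS, 2006.
\bibitem{GMZ17} C. Gao, Z. Ma, H. Zhou. Sparse CCA: adaptive estimation and computational barriers. Ann. Statist., 2017.
\bibitem{GHJS25} R. Ghosal, I. Hair, A. Jain, A. Sahai. Using the planted clique conjecture for cryptography: public-key encryption from planted clique and noisy $k$-LIN over expanders. STOC, 2025.
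\bibitem{GVV24} A. Gupte, N. Vafa, V. Vaikuntanathan. Sparse linear regression and lattice problems. arXiv:2402.14645, 2024.
\bibitem{JL09} I. Johnstone, A. Lu. On consistency and sparsity for principal components analysis in high dimensions. JASA, 2009.
\bibitem{KKMR24} J. Kelner, F. Koehler, R. Meka, D. Rohatgi. Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409, 2024.
\bibitem{KM25} N. Kocurek, P. Manohar. Spectral refutations of semirandom $k$-LIN over larger fields. 2025.
\bibitem{Mao26} S. Mao. Near optimal algorithms for noisy $k$-XOR under low-degree heuristic. arXiv:2604.10457, 2026.
\bibitem{WBS16} T. Wang, Q. Berthet, R. Samworth. Statistical and computational trade-offs in estimation of sparse principal components. Ann. Statist., 2016.
\end{thebibliography}
}

\appendix
\section*{Appendix}

Appendix~\ref{app:calc} contains the Hadamard, Gaussian and low-degree calculations. Appendix~\ref{app:proofs} counts the isolated cycles, analyzes Algorithm~\ref{alg:table}, and proves the main theorems.

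\section{Deferred calculations}\label{app:calc}

\subsection{The Hadamard transform}

\begin{lemma}\label{lem:had}
Let $Z\subset\F$ contain one element from each coset of $\{0,1\}$. Define $U_{z,c}=(q/2)^{-1/2}(-1)^{\Tr(cz)}$ for $z\in Z$ and $c\in H$. Then $U$ is orthogonal. For every $x_0\in\F$ it maps $((-1)^{\Tr(cx_0)})_{c\in H}$ to $\pm\sqrt{q/2}$ times a standard basis vector.
\end{lemma}

\begin{proof}
We have $\mathbf 1_H(c)=\frac12(1-(-1)^{\Tr c})$ and $\sum_{c\in\F}(-1)^{\Tr(cw)}=q\mathbf 1\{w=0\}$. Hence
\[
\sum_{c\in H}(-1)^{\Tr(cw)}=\tfrac q2\bigl(\mathbf 1\{w=0\}-\mathbf 1\{w=1\}\bigr).
\]
Taking $w=z+z'$ shows that the rows of the square matrix $U$ are orthonormal. Taking $w=z+x_0$ gives the second claim.
\end{proof}

The \emph{block Hadamard transform} of a mode is the orthogonal map $I_M\otimes U$. It preserves standard Gaussian noise. It sends the corresponding factor of the mean in \eqref{eq:table} to a vector with $M$ nonzero entries of equal magnitude.

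\subsection{From signs to Gaussians}

\begin{lemma}\label{lem:gauss}
Let $T=\log B\ge1$ and $0\le\mu T\le\beta\le1/2$, with $\beta>0$. Let $s$ be a random sign, and produce $Y$ from $s$ as in line 6 of Algorithm~\ref{alg:table}. If $\E s=0$, then $Y\sim\NN(0,1)$. If $\E s=\beta v$ with $v\in\{\pm1\}$, then
\[
\chi^2\bigl(\NN(\mu v,1)\,\|\,\mathrm{Law}(Y)\bigr)\le4\mu^4+12e^{-T^2/4}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the standard normal density. Since $\psi$ is odd and $|\mu\psi/\beta|\le1$, the density of $Y$ given $s$ is $\varphi\cdot(1+s\frac\mu\beta\psi)$. This proves the first claim. In the second case $Y$ has density $\varphi\cdot(1+\mu v\psi)\ge\varphi/2$. With $g\sim\NN(0,1)$, the divergence is therefore at most
\[
2\,\E\bigl(e^{\mu vg-\mu^2/2}-1-\mu v\psi(g)\bigr)^2
\le4\bigl(e^{\mu^2}-1-\mu^2\bigr)+4\mu^2\,\E\bigl[g^2\mathbf 1\{|g|>T\}\bigr].
\]
As $\mu\le1$, we have $e^{\mu^2}-1-\mu^2\le\mu^4$. By Cauchy--Schwarz the last expectation is at most $\sqrt6\,e^{-T^2/4}$.
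\end{proof}

\subsection{Proof of Proposition~\ref{prop:ld}}

\begin{proof}
Write $\chi(w)=(-1)^{\Tr w}$. The likelihood ratio is
\[
\Lambda=\E_x\prod_{j=1}^m\Bigl(1+\eps\sum_{\lambda\ne0}\chi\bigl(\lambda(y_j-\langle a_j,x\rangle)\bigr)\Bigr).
\]
Expand the product. The term indexed by a set $S$ of $s$ equations is
\[
\eps^s\sum_{\lambda\in(\F\setminus\{0\})^S}\chi\Bigl(\sum_{j\in S}\lambda_jy_j\Bigr)\,\mathbf 1\Bigl\{\sum_{j\in S}\lambda_ja_j=0\Bigr\}.
\]
It is orthogonal to every function that ignores some equation of $S$. Its squared norm is $\eps^{2s}(q-1)^sp_s$, where $p_s=\bP(a_1+\dots+a_s=0)$.

If this sum vanishes, then every unknown that occurs does so at least twice. So the union of the supports has size $v\le ts/2$. All supports lie in a given set of size $v$ with probability at most $(v/N)^{ts}$. Given the supports, the $v$ coordinates of the sum are independent, and each vanishes with probability at most $1/(q-1)$. Since $q\le N$, for $s\le D$ we get
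\[
p_s\le\sum_{v\le ts/2}\frac1{v!}\Bigl(\frac N{q-1}\Bigr)^v\Bigl(\frac vN\Bigr)^{ts}
\le3\left(\frac{(tD)^t}{(N(q-1))^{t/2}}\right)^{s}.
\]
There are at most $m^s$ sets $S$ of size $s$. Thus $\|\Lambda^{\le D}\|^2-1\le3\sum_{s\ge1}z^s$ with $z=2^{t/2}(tD)^tm\eps^2/\ms$, and $z\to0$.
\end{proof}

\section{Proofs of main theorems}\label{app:proofs}

Until the end of Appendix~\ref{app:table}, fix $r\ge1$ and an even $t=2h\ge4r+10$. Use the parameters \eqref{eq:params}, and assume that
\begin{equation}\label{eq:standing}
q=N^{\gamma+o(1)},\qquad N^{-1/2}\le\eps\le\eps_0:=\bigl((4t)^{-t}/20\bigr)^{1/\kappa},\qquad m\ge\eps^{-2+\kappa}\ms .
\end{equation}
Limits are taken as $N\to\infty$.

For large $N$ we have $2\le R\le N^{1-\kappa}+1\le A$. By the choice of $L$,
\begin{equation}\label{eq:RL}
A^{r+1}\le R^L\le A^{r+3},\qquad L=O(\log N).
\end{equation}
Also $\eps^2\ge R^{-1/(1-\kappa)}$ and $(r+3)/(1-\kappa)=r+4$. Hence
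\begin{equation}\label{eq:beta}
A^{-(r+4)}\le\beta^2\le1/4 .
\end{equation}

\subsection{Counting isolated cycles}

An input equation has a given support pattern with probability $M^t/\binom Nt\ge(4t)^{-t}$. By \eqref{eq:standing}, the expected number of suitable equations in a batch is at least
\[
\tfrac m5(4t)^{-t}\ge4\eps^{-2+2\kappa}\ms\ge2RP .
\]
A Chernoff bound shows that all four pools are filled with probability $1-o(1)$. Condition on which input equations have which pattern, and suppose that the pools are filled. Then all tails, heads and legs in the pools are independent uniform forms.

\begin{lemma}\label{lem:cycles}
With probability $1-o(1)$ there are at least $MA^{2r}/3$ isolated cycles, and they can be listed in time $\tilde O(mA^{r+3})$.
\end{lemma}

\begin{proof}
Call the pair consisting of $\head(E_j)$ and $\tail(E_{j+1})$ the $j$th \emph{junction}. Say that it \emph{matches} if the two forms have the same class.

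\emph{Step 1: the expected number of cycles.} Let $K$ be the number of cycles. There are $(1-o(1))(RP)^L$ sequences of distinct equations from the prescribed pools. Fix one. Each of its first $L-1$ junctions matches with probability $1/P$, and the last matches with probability $1/P_0$. These events are independent. Given that all match, the head classes are distinct with probability at least $1-L^2/P$.

The first $L-1$ junctions determine $\lambda_2,\dots,\lambda_L$ and do not involve $\head(E_L)$. That head is uniform among the $q-1$ forms in its class. So the last relation in Definition~\ref{def:cycle} holds with probability $1/(q-1)$. By \eqref{eq:RL},
\[
\E K=(1-o(1))\frac{R^LP}{P_0(q-1)}\ge(1-o(1))\frac{A^{2r+1}}{q-1}=(1-o(1))MA^{2r}.
\]

\emph{Step 2: overlaps.} Fix a sequence $\pi$ and condition on any values of its equations that make it a cycle. We bound the expected number of cycles $\pi'\ne\pi$ that share an equation with it. Call a position of $\pi'$ \emph{old} if its equation belongs to $\pi$, and \emph{new} otherwise.

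The tails of $\pi$ lie in distinct classes. So if two cyclically consecutive positions of $\pi'$ are old, the second equation is the successor of the first in $\pi$. If all positions were old we would have $\pi'=\pi$, because $\pi$ has only one equation from pool $1$. The old positions therefore form $s\ge1$ maximal cyclic runs, separated by $s$ arcs of new positions. A run is determined by its starting position, its length and its first equation. Hence there are at most $L^{3s}$ choices for the runs.

Fix the runs, and let $f\le L$ be the number of new positions. These can be filled in at most $(RP)^f$ ways. Exactly $f+s$ junctions involve a new equation. Each contains a fresh uniform form that appears in no other junction, so they match independently. At most one of them matches with probability $1/P_0$, and the others match with probability $1/P\le1/P_0$. The expected number of $\pi'$ is thus at most
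\[
\sum_{s\ge1}L^{3s}\frac{R^L}{P^{s-1}P_0}\le\frac{2L^3R^L}{P_0}\le2L^3A^{2r+4-h}\le\frac{2L^3}A=o(1).
\]
Here we used \eqref{eq:RL}, $P_0\ge A^{h-r-1}$ and $h\ge2r+5$.

\emph{Step 3: concentration.} Let $J$ be the number of ordered pairs of distinct cycles that share an equation. Step 2 gives $\E J=o(\E K)$. Two sequences with no common equation are cycles independently, so $\operatorname{Var}K\le\E K+\E J=O(\E K)$. At least $K-J$ cycles are isolated. By the inequalities of Chebyshev and Markov, $K-J\ge\E K/2$ with probability $1-o(1)$.

\emph{Step 4: running time.} Sort each pool by tail class, and grow sequences of distinct equations one matching junction at a time. The expected number of partial sequences of length $j$ is at most $PR^j$. Their expected total is at most $LPR^L\le LmA^{r+3}$. We stop if the count exceeds $\log N$ times this bound, which happens with probability $o(1)$. Isolated cycles are then found by counting how often each equation is used.
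\end{proof}

\subsection{Analysis of the table}\label{app:table}

\begin{proposition}\label{prop:table}
Let $\mu^2\le B^{-r-9/2}$. In the null case, the output of Algorithm~\ref{alg:table} is within total variation distance $o(1)$ of a standard Gaussian tensor. In the planted case it is within $o(1)$ of \eqref{eq:table}, uniformly in the secret $x$.
\end{proposition}

\begin{proof}
Condition on all heads and tails, and assume the event of Lemma~\ref{lem:cycles}. This fixes the isolated cycles and their multipliers. The legs and the corruptions remain independent, with their original laws.

The derived equation of a cycle has coefficient vector $\ell+\lambda_L\ell'$, where $\ell$ and $\ell'$ are its two legs. This is a uniform $(\mathcal L\cup\mathcal L')$-form. In the planted case, with probability $\eps^L=\beta$ no equation of the cycle is corrupted, and then the derived equation holds at $x$. Otherwise its right-hand side contains a nonzero multiple of an independent uniform element, and so is uniform. In the null case it is always uniform. Isolated cycles are disjoint, so their derived equations are independent.

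There are $A^{2r}$ possible coefficient vectors and at least $MA^{2r}/3$ derived equations. Some $a\in I$ is missed with probability at most $B^{2r}e^{-M/3}=o(1)$. Condition also on the legs, and assume that none is missed. The signs $s_a$ are then independent. Their means are $0$ in the null case and $\beta(-1)^{\Tr\langle a,x\rangle}$ in the planted case.

By \eqref{eq:beta} and $A\le2B$, we have $\mu\log B\le\beta\le1/2$ for large $N$. So Lemma~\ref{lem:gauss} applies to each entry. The null output is exactly standard Gaussian. In the planted case, relative entropy is additive over entries and is at most the $\chi^2$ divergence. The relative entropy of \eqref{eq:table} with respect to the output is therefore at most
\[
B^{2r}\bigl(4\mu^4+12e^{-(\log B)^2/4}\bigr)\le4B^{-9}+o(1).
\]
Pinsker's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

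\begin{proof}
\emph{Parameters.} Let $\nu=\min\{1,(1+\gamma)\sigma\}$, so that $\min\{d,k^{1+\gamma}\}=d^{\nu+o(1)}$. Take an integer $\omega\ge\max\{16/\eta,4/\alpha,4/\nu\}$. Choose even integers
\[
r_1\in[\alpha\omega-3,\alpha\omega-1],\qquad r_2\in[\nu\omega-3,\nu\omega-1].
\]
Both are positive. Set $r=(r_1+r_2)/2$, $\kappa=1/(r+4)$ and $t_0=4r+10$. For even $t\ge t_0$, take $\eps_0$ from \eqref{eq:standing} and put $d=B^\omega$.

For large $N$ we have $B^{r_1}\le n$ and $B^{r_2}\le d$, so the padding step is possible. Since $M=B^{1/(1+\gamma)+o(1)}$,
\[
M^{r_2}\le B^{(\nu\omega-1)/(1+\gamma)+o(1)}\le B^{\sigma\omega-1/2+o(1)}\le k .
\]
Finally,
\[
(n\theta)^2=n\cdot n\theta^2\le B^{(\alpha+\nu-\eta)\omega+o(1)}\le B^{2r+6-16+o(1)}.
\]
Hence $\mu^2=2n\theta/B^{2r}\le B^{-r-5+o(1)}$, and Proposition~\ref{prop:table} applies. At a cost of $o(1)$ in total variation, we may replace $Y$ by its ideal law.

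\emph{Null case.} Orthogonal maps, padding and the final mixture all preserve the standard Gaussian law. So $X$ has the law of $H_0$.

\emph{Planted case.} The mean of $Y$ has rank one and squared norm $\mu^2B^{2r}=2n\theta$. By Lemma~\ref{lem:had},
\[
Y'=\sqrt{2n\theta}\,vu^\top+W .
\]
Here $v$ is a unit vector, $W$ is standard Gaussian, and $u$ is a flat unit vector with $M^{r_2}\le k$ nonzero entries. Given $O$ and $\zeta$, the matrix $W''=\sqrt\tau\,OW+\sqrt{1-\tau}\,W'$ is standard Gaussian. It is therefore independent of $(O,\zeta)$. Unless $\zeta>2n$, which has probability $e^{-\Omega(n)}$,
\[
X=\sqrt\theta\,\bigl(\sqrt\zeta\,Ov\bigr)u^\top+W'' .
\]
The vector $Ov$ is uniform on the sphere and independent of $\zeta$, so $\sqrt\zeta\,Ov\sim\NN(0,I_n)$. The right-hand side thus has independent rows with law $\NN(0,I_d+\theta uu^\top)$. Condition~\ref{cond:box} now bounds both errors by $\delta+o(1)$.

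\emph{Time.} Apart from the call to $\spca$, the cost is $\tilde O(mA^{r+3})+\mathrm{poly}(n,d)$, where the polynomial does not depend on $t$. As $m\ge(Nq)^{t/2-1}$, this is $m^{1+O(1/t)}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:hard}}

\begin{proof}
A test as in part 1 gives, by Theorem~\ref{thm:main} with $\gamma=1$, a constant $\kappa$ and a polynomial-time test for sparse LPN with errors $1/4+o(1)$. It works for every large even $t$ and every sequence $\eps\to0$ allowed in Hypothesis~\ref{hyp}. This contradicts $\mathsf{LPN}(1)$.

For parts 2 and 3 we build a test from $2n$ samples, to which part 1 applies with $\eta/2$ in place of $\eta$. Run the estimator on the first $n$ samples, and let $X'$ be the matrix of the others.

In part 2, given $\hat u$, the statistic $\|X'\hat u\|^2/n$ is distributed as $\chi^2_n/n$ under $H_0$. Under $H_1$ it is distributed as $(1+\theta\langle\hat u,u\rangle^2)\chi_n^2/n$. Threshold it at $1+c\theta/2$. Since $n\min\{1,\theta^2\}\to\infty$, both errors are at most $1/5+o(1)$.

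In part 3, let $\hat S$ be the output, truncated to at most $k$ elements. Consider $\|X'_{\hat S}\|_F^2/n-|\hat S|$. Under $H_0$ it has mean $0$ and variance at most $2k/n$. Under $H_1$, when $\hat S$ is correct, it has mean $\theta$ and variance at most $2(k+(1+\theta)^2)/n$. Threshold it at $\theta/2$. Chebyshev's inequality again bounds both errors by $1/5+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tensor}}

\begin{proof}
Define $\nu$ as above, and take an integer $\omega\ge\max\{(3p/2+5)/\eta,\,4/\nu\}$. Choose an even $r_0\in[\nu\omega-3,\nu\omega-1]$, and set $r=pr_0/2$ and $d=B^\omega$. As before, $B^{r_0}\le d$ and $M^{r_0}\le k$. Put $\mu^2=\rho^2/B^{2r}$. Then
\[
\mu^2\le B^{(p\nu/2-\eta)\omega-2r+o(1)}\le B^{-r+3p/2-\eta\omega+o(1)}\le B^{-r-5+o(1)},
\]
so Proposition~\ref{prop:table} applies for every even $t\ge4r+10$.

Apply the block Hadamard transform to all $2r$ modes of $Y$. Merge the modes into $p$ groups of $r_0$, and pad each side to length $d$ with standard Gaussians. Up to total variation $o(1)$, the result is $W$ in the null case. In the planted case it is $\rho\,u_1\otimes\cdots\otimes u_p+W$ with each $u_i$ flat $k$-sparse. A polynomial-time test with errors at most $1/4$ would therefore contradict $\mathsf{LPN}(\gamma)$ with $\kappa=1/(r+4)$.
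\end{proof}

\end{document}
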